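\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumptionA}{Assumption A}
\def\E{\mathbb E}\def\PP{\mathbb P}\def\R{\mathbb R}\def\T{\mathbb T}
\def\cP{\mathcal P}\def\cL{\mathcal L}\def\cW{\mathcal W}\def\cR{\mathcal R}
\def\cC{\mathcal C}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cF{\mathcal F}
\def\cE{\mathcal E}\def\cS{\mathcal S}\def\cQ{\mathcal Q}
\def\eps{\varepsilon}\def\rd{\mathrm d}\def\ro{\mathrm o}
\DeclareMathOperator{\dg}{dg}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Law}{Law}

\title[From concentration back to the master equation]{From concentration of measure back to the master equation: Nash equilibria on complete and sparse networks}
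\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider closed-loop Nash equilibria of $n$-player stochastic differential games with idiosyncratic and common noise. The costs are smooth and periodic, the horizon is arbitrary, and no monotonicity is assumed. A smooth solution of the master equation is known to make these equilibria concentrate. We identify the regularity that is needed and prove the converse. Three properties are equivalent: the master equation has a Lipschitz solution; the equilibrium empirical measure fluctuates at order $n^{-1/2}$ in some negative Sobolev norm; the equilibrium satisfies Talagrand's inequality with a constant independent of $n$. The last two are understood conditionally on the common noise and uniformly in the starting point. All three are equivalent to a dimension-free Lipschitz bound for the Nash feedback on every sufficiently good expander, including expanders of bounded degree. From this bound we deduce a full large deviation principle, for each path of the common noise, on expanders whose degrees may diverge arbitrarily slowly. We also prove that equilibria converge along locally convergent sequences of good expanders of fixed degree, such as random regular graphs of large degree.
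\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Description of the model.} There are $n$ players on the torus $\T^d$. Player $i$ chooses a feedback $\alpha^i$, moves according to
\begin{equation}\label{dyn}
dX^i_t=\alpha^i(t,X_t)\,dt+\sigma\,dB^i_t+\sigma_0\,dW_t,\qquad X_t=(X^1_t,\dots,X^n_t),
\end{equation}
and pays
\begin{equation}\label{cost}
\E\Big[\int_0^T\big(L(X^i_t,\alpha^i(t,X_t))+F(X^i_t,m^{(i)}_{X_t})\big)dt+G(X^i_T,m^{(i)}_{X_T})\Big],
\qquad m^{(i)}_x=\sum_{j}\pi_{ij}\delta_{x_j}.
\end{equation}
The matrix $\Pi=(\pi_{ij})$ is doubly stochastic with zero diagonal, and we call it a \emph{network}. The complete graph, where $\pi_{ij}=1/(n-1)$ for $j\ne i$, gives the symmetric game of mean field game (MFG) theory. A $\Delta$-regular graph gives the network with weight $1/\Delta$ on each edge. With $J$ the matrix whose entries all equal $1/n$, and $\|\cdot\|$ the operator norm, we set
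\begin{equation}\label{eps}
\eps(\Pi)=\|\Pi-J\|+n^{-1/2}.
\end{equation}
This number can be small on a very sparse network. By Friedman's theorem \cite{Fr}, a uniformly random $\Delta$-regular graph, with $\Delta\ge3$ fixed, has $\eps\le 2/\sqrt\Delta$ with probability tending to one.

On the complete graph, Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} proved that Nash equilibria converge to the MFG equilibrium when the master equation has a classical solution. Under a hypothesis of the same kind, Delarue, Lacker and Ramanan obtained a central limit theorem \cite{DLR1}, and then concentration bounds and a large deviation principle (LDP) \cite{DLR2}. They ask in \cite[Section 8]{DLR2} how much regularity of the master equation this theory requires. They also leave open concentration in the presence of common noise, since their main estimate has no apparent conditional version \cite[Section 5.4]{DLR2}.

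\medskip
\emph{Main results and strategy of proof.} We show that, for concentration, the first question has an exact answer. The answer also settles the second question, and it extends to sparse networks.

\begin{enumerate}
\item The master equation has a Lipschitz solution \emph{if and only if} the equilibrium empirical measure has conditional variance of order $1/n$, uniformly in the starting point (Theorem \ref{main}). An arbitrarily weak Sobolev norm may be used, and a subsequence of values of $n$ suffices. In particular, this variance bound fails for every game whose mean field limit has two strong equilibria from some initial condition (Corollary \ref{nonunique}).
\item When these conditions hold, the Nash feedback is Lipschitz on $(\T^d)^n$, with one constant for all $n$ and all networks with $\eps(\Pi)\le\eps_0$. The equilibrium then satisfies a dimension-free Talagrand inequality given the common noise. Thus a weak variance bound on the complete graph improves itself to Gaussian concentration of all Lipschitz functionals of the paths, on all good expanders.
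\item Under the same conditions, the equilibrium is within $C\eps(\Pi)$ of the McKean--Vlasov particle system for \emph{every} realization of the noises. This gives a full LDP, conditionally on the common noise, whenever $\eps(\Pi_n)\to0$ (Theorem \ref{ldp}).
\item Under the same conditions, on good expanders of fixed degree, the equilibrium empirical measure converges as soon as the graphs converge locally (Theorem \ref{sparse}). Neither the horizon nor the interaction has to be small.
\end{enumerate}

The comparison in \cite{CDLL,DLR2} controls the feedback along equilibrium trajectories. We instead bound, pointwise and in operator norm, the matrix $A=(D_jD_iv^i)_{i,j}$ formed from the value functions. We assume $\|A\|\le K$ on a terminal time interval and improve the bound to $K/2$. The diagonal blocks of $A$ turn out to be bounded independently of $K$, so the issue is the off-diagonal part $O$. We bound it in two ways.

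The first uses the master equation. Expansion forces $O$ to be nearly constant over displacements of length $o(\sqrt n)$. Its norm can therefore be read from a macroscopic difference quotient, which a Lipschitz solution controls. No derivative of that solution is used.

The second uses fluctuations. The matrix $O$ is expressed through the linear response of the empirical measure to a change of initial state. If the variance is at most $\kappa/n$, an integration by parts over a time window of length $1/K$ bounds this response by $C\sqrt{(1+\kappa)K}$. This is sublinear in $K$, so the estimate closes.

\medskip
\emph{Earlier work.} The closest results are those of Cirant and Redaelli \cite{CR} and of Cirant, Jackson and Redaelli \cite{CJR}, who prove estimates on Nash systems that are uniform in $n$ under semimonotonicity conditions. The first paper treats interactions of size $1/n$. On regular graphs, the closed-loop results of the second require $\Delta\gg\sqrt n$. We take from them the continuation argument, the splitting of $A$ into diagonal and off-diagonal parts, and the view of the differentiated Nash system as a perturbation of the Pontryagin system. The passage from uniform estimates to a limit by compactness goes back to Lions and is carried out in \cite{CR}. Lipschitz solutions of master equations are studied in \cite{BLL}, and are closely related to the master fields of \cite{CD}.

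Other refinements of the limit theory include convergence without uniqueness \cite{La}, convergence for nonsmooth monotone data \cite{MZ}, sharp propagation of chaos under a smooth master equation \cite{AL}, and a Laplace principle for games with interaction through the controls \cite{LT}. We know of no earlier result that recovers the master equation from the size of the fluctuations. The principle that covariance bounds, uniform over a family of conditionings, yield functional inequalities is familiar for Gibbs measures; see \cite{BBD}.

On graphs of bounded degree, closed-loop games have been analyzed for a linear-quadratic model on transitive graphs by Lacker and Soret \cite{LS}, who raise the question of local limits, and on short horizons by Redaelli \cite{Re}. Open-loop games are treated in \cite{CR2}, and local limits under a contraction condition in \cite{NT}. For uncontrolled diffusions, see \cite{LRW} on local limits and \cite{OR} on large deviations with diverging degrees.

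\medskip
\emph{Required assumptions and examples.} We work on the torus, with a separated Hamiltonian and smooth data. In these respects the setting is narrower than that of \cite{DLR2} and close to that of \cite{CDLL}. We make no standing assumption on the solvability of the master equation or of the Nash system. Section \ref{s:example} gives a family of games in which both sides of the dichotomy occur.

\medskip
\emph{Organization of the paper.} Section \ref{s:setup} sets up the games, and Section \ref{s:results} states the results. Section \ref{s:est} contains the estimates on the Nash system. Sections \ref{s:conc}, \ref{s:ldp} and \ref{s:sparse} prove the equivalence, the LDP and the local limit theorem. We end with the example and some open problems.

\section{Nash systems and master equations}\label{s:setup}

\subsection{Notation and model inputs}
We write $|M|$ for the Euclidean norm of any array and $\|M\|$ for the operator norm of a matrix. Thus $|MM'|\le\min(\|M\||M'|,|M|\|M'\|)$. Functions on a torus are identified with periodic functions, and for points of a torus $|x-x'|$ is the geodesic distance. The space $\cC=C([0,T];\T^d)$ carries the uniform distance $d_\infty$, and $\cC^n$ carries
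\[
d_{n,2}(x,x')=\Big(\sum_i d_\infty(x^i,x'^i)^2\Big)^{1/2}.
\]
The same notation is used on subintervals of $[0,T]$.

For $n$ points or paths, $m^n_x=\frac1n\sum_i\delta_{x_i}$. We write $\cW_p$ for the Wasserstein distances and $\cR(\cdot|\cdot)$ for relative entropy. A probability measure $\nu$ satisfies $T_2(\kappa)$ if $\cW_2^2(\nu',\nu)\le2\kappa\cR(\nu'|\nu)$ for all $\nu'$. For a signed measure $\nu$ on $\T^d$ and $q>d/2$, put
\[
\|\nu\|_{-q}^2=\sum_{k\in\mathbb Z^d}(1+|k|^2)^{-q}|\widehat\nu(k)|^2 .
\]
This Hilbert norm is bounded on $\cP(\T^d)$ and metrizes weak convergence there.

The linear derivative of $F$ is defined by
\[
F(x,m')-F(x,m)=\int_0^1\!\!\int\frac{\delta F}{\delta m}(x,(1-u)m+um',y)\,(m'-m)(dy)\,du,
\]
and $D_mF=D_y\frac{\delta F}{\delta m}$. The processes $W,B^1,B^2,\dots$ are independent $d$-dimensional Brownian motions.

\subsection{Assumptions}
The following assumption is in force throughout.

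\begin{assumptionA}\
\begin{enumerate}
\item $\sigma>0$ and $\sigma_0\ge0$.
\item $L(x,a)=\sup_p(-a\cdot p-H(x,p))$, where $H\in C^\infty(\T^d\times\R^d)$ is convex in $p$ and satisfies $|H_x(x,p)|\le c_0(1+|p|)$.
\item $F,G:\T^d\times\cP(\T^d)\to\R$ have linear derivatives of all orders. The functions $F,G$ and these derivatives are $C^\infty$ in the space variables, and all their space derivatives are jointly continuous.
\end{enumerate}
\end{assumptionA}

We enlarge $c_0$ so that $|D_xF|,|D_xG|\le c_0$. By (3), for every $q>d/2$,
\begin{equation}\label{weaklip}
|D_xF(x,m)-D_xF(x,m')|+|D^2_xF(x,m)-D^2_xF(x,m')|\le C(q)\|m-m'\|_{-q},
\end{equation}
and the same holds for $G$. By \emph{the data} we mean $d,T,\sigma,\sigma_0,H,F,G$.

\subsection{Nash systems and $n$-player games}
Given a network, put $f^i(x)=F(x_i,m^{(i)}_x)$ and $g^i(x)=G(x_i,m^{(i)}_x)$. The Nash system is
\begin{equation}\label{nash}
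\partial_tv^i+\mathcal Dv^i-H(x_i,D_iv^i)-\sum_{j\ne i}H_p(x_j,D_jv^j)\cdot D_jv^i+f^i=0,\qquad v^i(T)=g^i,
\end{equation}
where $D_j=D_{x_j}$ and $\mathcal D=\frac{\sigma^2}2\sum_j\Tr D^2_{jj}+\frac{\sigma_0^2}2\sum_{j,k}\Tr D^2_{jk}$. This is a semilinear parabolic system on a compact manifold. It has a unique maximal smooth solution, which extends backward in time as long as $Dv$ stays bounded \cite[Chapter 15]{Tay}. We call the network \emph{solvable} if this solution exists on $[0,T]$. The usual verification argument then shows that the feedbacks
\[
b^i(t,x)=-H_p(x_i,Y^i(t,x)),\qquad Y^i=D_iv^i,
\]
form a Nash equilibrium of \eqref{dyn}--\eqref{cost}.

Since the noise is additive, the equilibrium can be defined path by path. For a continuous input $z=(z^1,\dots,z^n)$ on $[t,T]$, let $\cS(z)$ be the solution of
\[
X_s=z_s+\int_t^sb(u,X_u)\,du.
\]
The equilibrium $X^{t,x}$ started from $(t,x)$ is $\cS(z)$ with $z^i_s=x_i+\sigma(B^i_s-B^i_t)+\sigma_0(W_s-W_t)$. Conditioning on $W=w$ always means substituting the continuous path $w$, with $w_0=0$, in this formula.

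\subsection{The mean field game and master equation}
The master equation for $U(t,x,m)$, with $U(T)=G$ and $\bar\sigma^2=\sigma^2+\sigma_0^2$, is
\begin{align*}
0={}&\partial_tU+\tfrac{\bar\sigma^2}2\Tr D_x^2U-H(x,D_xU)+F+\tfrac{\sigma_0^2}2\iint\Tr D^2_mU\,dm\,dm\\
&+\int\Big(\tfrac{\bar\sigma^2}2\Tr D_yD_mU+\sigma_0^2\Tr D_xD_mU-H_p(y,D_xU(t,y,m))\cdot D_mU\Big)m(dy).
\end{align*}
We use only the integral form of the equation for $V=D_xU$, in the spirit of \cite{BLL}.

Let $V:[0,T]\times\T^d\times\cP(\T^d)\to\R^d$ be continuous, with
\begin{equation}\label{LV}
|V(t,x,m)-V(t,x',m')|\le L_V\big(|x-x'|+\cW_2(m,m')\big).
\end{equation}
Put $\widetilde b(t,x,m)=-H_p(x,V(t,x,m))$. This drift is bounded and Lipschitz. Hence for each $(t,m)$ the McKean--Vlasov system
\begin{equation}\label{mkv}
d\cX^y_s=\widetilde b(s,\cX^y_s,\mu_s)\,ds+\sigma\,dB^1_s+\sigma_0\,dW_s,\quad \cX^y_t=y,\quad \mu_s=\int\Law(\cX^y_s|W)\,m(dy)
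\end{equation}
has a unique solution.

\begin{definition}
Such a function $V$ is a \emph{Lipschitz solution} of the master equation if, for all $(t,y,m)$,
\begin{equation}\label{mild}
V(t,y,m)=\E\Big[D_xG(\cX^y_T,\mu_T)+\int_t^T\big(D_xF(\cX^y_s,\mu_s)-H_x(\cX^y_s,V(s,\cX^y_s,\mu_s))\big)ds\Big].
\end{equation}
\end{definition}

The gradient of a smooth solution is a Lipschitz solution, by It\^o's formula. In particular, one exists in the monotone setting of \cite{CDLL}. By the Markov property of \eqref{mkv}, the process $\cY_s=V(s,\cX_s,\mu_s)$ solves the Pontryagin system
\begin{equation}\label{fb}
\begin{split}
d\cX_s&=-H_p(\cX_s,\cY_s)\,ds+\sigma\,dB^1_s+\sigma_0\,dW_s,\\
\cY_s&=\E\Big[D_xG(\cX_T,\mu_T)+\int_s^T\big(D_xF(\cX_u,\mu_u)-H_x(\cX_u,\cY_u)\big)du\,\Big|\,\cF_s\Big].
\end{split}
\end{equation}
Here $(\cF_s)$ is generated by the Brownian motions and the initial states, which are independent of them. A \emph{strong equilibrium} from $(t,m)$ is a solution of \eqref{fb}, adapted to $(\cX_t,B^1,W)$, with $\cY$ bounded, $\cX_t\sim m$ and $\mu_s=\Law(\cX_s|W)$.

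\section{Statements of main results}\label{s:results}

\subsection{Concentration and the master equation}
For the complete graph on $n$ vertices and $q>d/2$, define
\[
\kappa_n(q)=n\sup_{0\le t\le s\le T}\ \sup_{x\in(\T^d)^n}\E\big\|m^n_{X^{t,x}_s}-\E[m^n_{X^{t,x}_s}\,|\,W]\big\|_{-q}^2 .
\]
We set $\kappa_n(q)=\infty$ if this network is not solvable. That case does not arise when $H$ is globally Lipschitz, for instance; see \cite{CDLL}.

\begin{theorem}\label{main}
The following are equivalent.
\begin{enumerate}[(a)]
\item The master equation has a Lipschitz solution.
\item There are $\eps_0>0$ and $K<\infty$ such that every network with $\eps(\Pi)\le\eps_0$ is solvable and satisfies, for all $i,t,x,x'$,
\[
|Y^i(t,x)|\le K,\qquad \sum_{j=1}^n|Y^j(t,x)-Y^j(t,x')|^2\le K^2\sum_{j=1}^n|x_j-x'_j|^2 .
\]
\item There are $\eps_0>0$ and $\kappa<\infty$ such that every network with $\eps(\Pi)\le\eps_0$ is solvable and, for all $t,x,w$, the law of $X^{t,x}$ given $W=w$ satisfies $T_2(\kappa)$ for the distance $d_{n,2}$.
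\item $\liminf_{n\to\infty}\kappa_n(q)<\infty$ for some $q>d/2$.
\end{enumerate}
\end{theorem}

The proof shows that if $\kappa_n(q)\le\kappa$ and $n$ is large enough in terms of $\kappa$, then the Lipschitz constant of $Y$ on the complete graph is at most $C(1+\kappa)$.

\begin{corollary}\label{nonunique}
Suppose that from some $(t,m)$ there are two strong equilibria with different flows $\mu$. Then $\kappa_n(q)\to\infty$ for every $q>d/2$.
\end{corollary}

In the remaining statements we assume (a), and $\eps_0$ is the constant produced in Section \ref{s:ab}. The process $X$ is the equilibrium started at time $0$ from i.i.d.\ states with law $\mu_0$, independent of the Brownian motions.

\begin{corollary}\label{conc}
If $\mu_0$ satisfies $T_2(\kappa_0)$, there is $\delta>0$ such that
\[
\PP\big(\Phi(X)-\E[\Phi(X)|W]>a\,\big|\,W\big)\le e^{-\delta a^2}
\]
for every network with $\eps(\Pi)\le\eps_0$, every $a>0$, and every $\Phi$ that is $1$-Lipschitz for $d_{n,2}$.
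\end{corollary}

On the complete graph with $\sigma_0=0$, this corresponds to \cite[Theorem 3.4]{DLR2}, without the additional $n$-dependent term that appears there.

\subsection{Large deviations}
Let $\overline X$ be the McKean--Vlasov particle system
\[
d\overline X^i_t=\widetilde b(t,\overline X^i_t,m^n_{\overline X_t})\,dt+\sigma\,dB^i_t+\sigma_0\,dW_t,\qquad\overline X_0=X_0 .
\]
It does not depend on the network. For $M\in\cP(\cC)$ with time marginals $M_t$, let $\PP^{M,w}$ be the law of the solution of
\[
x_t=X^1_0+\int_0^t\widetilde b(s,x_s,M_s)\,ds+\sigma B^1_t+\sigma_0w_t .
\]
The MFG equilibrium $\mu^w\in\cP(\cC)$ is the unique solution of $M=\PP^{M,w}$.

\begin{theorem}\label{ldp}
There is $C<\infty$ such that, for every network with $\eps(\Pi)\le\eps_0$ and every realization of $(X_0,B,W)$,
\begin{equation}\label{sure}
\cW_2(m^n_X,m^n_{\overline X})\le n^{-1/2}d_{n,2}(X,\overline X)\le C\eps(\Pi).
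\end{equation}
Let $\Pi_n$ be networks of size $n$ with $\eps(\Pi_n)\to0$. Then, for every $w$, the laws of $m^n_X$ given $W=w$ satisfy an LDP on $\cP(\cC)$ with speed $n$ and good rate function $I^w(M)=\cR(M|\PP^{M,w})$.
\end{theorem}

By contraction, the flows $(m^n_{X_t})_{t\in[0,T]}$ also satisfy a full conditional LDP. Without conditioning, \cite{DLR2} obtains a weak LDP whose rate function has noncompact level sets when $\sigma_0\neq0$.

\subsection{Graphs of bounded degree}
Let $\mathscr G_\Delta$ be the class of finite $\Delta$-regular graphs with $\eps\le\eps_0$. A sequence of graphs \emph{converges locally} \cite{BS} if, for each $R$, the law of the isomorphism class of the $R$-ball around a uniform vertex converges.

\begin{theorem}\label{sparse}
Fix $\Delta$. Let $\mathsf G_n\in\mathscr G_\Delta$ have $n$ vertices, where $n\to\infty$ along a subsequence, and suppose that $\mathsf G_n$ converges locally. Then, for every $w$, given $W=w$ the measure $m^n_X$ converges in probability to a deterministic $M^w\in\cP(\cC)$. The limit depends on the graphs only through their local limit, and
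\[
\cW_2(M^w,\mu^w)\le C\liminf_n\eps(\mathsf G_n).
\]
\end{theorem}

Random $\Delta$-regular graphs converge locally, in probability, to the regular tree. So for every $\Delta\ge\max(3,4/\eps_0^2)$ their equilibrium empirical measures converge in probability, to a limit within $C/\sqrt\Delta$ of the MFG equilibrium.

\section{Main estimates}\label{s:est}

Fix a network with $\eps=\eps(\Pi)\le1$ and a smooth solution of \eqref{nash} on $[t_0,T]$. The letter $C$ denotes constants that depend only on the data, and $C_K$ may also depend on the number $K$ introduced below. Neither depends on $n$, $\Pi$ or $t_0$. The distinction between $C$ and $C_K$ is essential to the argument.

\subsection{The differentiated Nash system}
Our matrices consist of $n\times n$ blocks, of size $1\times d$ or $d\times d$. We write $[M]_\rd$ and $[M]_\ro$ for the diagonal and off-diagonal block parts. Then $\|[M]_\rd\|\le\|M\|$ and $\|[M]_\ro\|\le2\|M\|$. If the blocks are $1\times d$, then $\dg M\in(\R^d)^n$ is the vector of diagonal blocks. Define
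\[
P=(D_jv^i)_{i,j},\quad Y=\dg P,\quad Z=[P]_\ro,\quad A=DY,\quad A_\rd=[A]_\rd,\quad O=[A]_\ro,\quad Q=Db .
\]
Derivatives of $H$ are evaluated at $(x_i,Y^i)$. Thus $H_x$ is a vector, and $H_{xx},H_{xp},H_{px},H_{pp}$ are block diagonal, with $H_{xp}$ the Jacobian of $H_x$ in $p$. We have
\[
Q=Q_\rd-H_{pp}O,\qquad Q_\rd=-H_{px}-H_{pp}A_\rd .
\]
Let $\cL=\partial_t+\mathcal D+b\cdot D$, acting entrywise. Differentiating \eqref{nash} once gives
\begin{equation}\label{eqP}
\cL Y=H_x-\dg Df-r,\qquad r=\dg(ZQ),\qquad \cL Z=-[Df]_\ro-[ZQ]_\ro .
\end{equation}
For a constant direction $\xi\in(\R^d)^n$ and any smooth $\varphi$,
\begin{equation}\label{comm}
\cL\partial_\xi\varphi=\partial_\xi\cL\varphi-\partial_{Q\xi}\varphi .
\end{equation}
Put $S_f=D(\dg Df)$ and $S_g=D(\dg Dg)$. By \eqref{eqP} and \eqref{comm},
\[
\cL A=H_{xx}+H_{xp}A-S_f-Dr-AQ,\qquad A(T)=S_g .
\]
The diagonal and off-diagonal parts of this equation are
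\begin{align}
\cL A_\rd&=H_{xx}+H_{xp}A_\rd-A_\rd Q_\rd-[S_f]_\rd-[OQ]_\rd-[Dr]_\rd,\label{eqAd}\\
\cL O&=\Gamma O-OQ-[S_f]_\ro+\cE,\label{eqO}
\end{align}
where $\Gamma=H_{xp}+A_\rd H_{pp}$ is block diagonal and $\cE=[OQ]_\rd-[Dr]_\ro$.

Expansion enters through one inequality. Identify $\theta\in[0,\infty)^n$ with the diagonal matrix that multiplies the $i$th block by $\theta_i$, and put
\[
\langle\theta\rangle=\eps\max_i\theta_i+n^{-1/2}|\theta| .
\]
Writing $\Pi=(\Pi-J)+J$, we get
\begin{equation}\label{mix}
\|\theta\Pi\|\le\langle\theta\rangle,\qquad\|\Pi\theta\|\le\langle\theta\rangle .
\end{equation}
A coordinate vector $\theta$ has $\langle\theta\rangle\le2\eps$. If $\Theta$ is block diagonal with $\|\Theta_{ii}\|\le\theta_i$, then $\|\Theta M\|\le\|\theta M\|$ and $\|M\Theta\|\le\|M\theta\|$.

\begin{lemma}\label{data}
The following hold for $f$, and likewise for $g$.
\begin{enumerate}[(i)]
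\item $\|Df\|+\|S_f\|\le C$, and each row of $[Df]_\ro$ has norm at most $C\eps$.
\item $\|\theta[S_f]_\ro\|+\|[S_f]_\ro\theta\|\le C\langle\theta\rangle$.
\item $|\partial_\xi Df|\le C|\xi|$.
\item $\|[S_f(x)-S_f(x')]_\ro\|\le C(\eps+n^{-1/2}|x-x'|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal blocks of $Df$ and $S_f$ are $D_xF(x_i,m^{(i)}_x)$ and $D^2_xF(x_i,m^{(i)}_x)$. For $j\ne i$ the blocks are
\[
\pi_{ij}D_mF(x_i,m^{(i)}_x,x_j)\quad\text{and}\quad\pi_{ij}D_mD_xF(x_i,m^{(i)}_x,x_j).
\]
If the norms of the blocks of a matrix are dominated by the entries of a nonnegative matrix, then so is its operator norm. With $\|\Pi\|\le1$ and \eqref{mix}, this proves (i) and (ii).

For (iii), let $a_i=|\xi_i|$ and $\theta=a+\Pi a$, so that $|\theta|\le2|\xi|$. The blocks of $\partial_\xi Df$ are bounded by $C\theta_i$ on the diagonal and by $C\pi_{ij}(\theta_i+\theta_j)$ off it. Square and sum, using $\pi_{ij}^2\le\pi_{ij}$.

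For (iv), let $a_i$ be the torus distance from $x_i$ to $x_i'$, and again $\theta=a+\Pi a$. The blocks are bounded by $C\pi_{ij}(\theta_i+\theta_j)$. Since $\max_i\theta_i\le C$ and $|\theta|\le2|x-x'|$, the claim follows from \eqref{mix}.
\end{proof}

\subsection{A priori estimates}
Put $R_0=(c_0+(2c_0+1)T)e^{c_0T}$. For $K\ge1$, consider the hypothesis
\begin{equation}\tag{$B_K$}\label{BK}
\max_i|Y^i|\le R_0+1\quad\text{and}\quad\|A\|\le K\qquad\text{on }[t_0,T]\times(\T^d)^n .
\end{equation}
Under \eqref{BK}, all derivatives of $H$ that occur below are bounded by $C$, and $\|Q\|\le CK$.

Write $X=X^{t,x}$. For smooth array-valued $\varphi$, It\^o's formula gives
\begin{equation}\label{FK}
\varphi(t,x)=\E\Big[\varphi(T,X_T)-\int_t^T\cL\varphi(s,X_s)\,ds\Big].
\end{equation}
The derivative $\xi_s=\partial_\xi X^{t,x}_s$ solves
\begin{equation}\label{tangent}
\dot\xi_s=Q(s,X_s)\xi_s,\quad\xi_t=\xi,\qquad\text{so that}\quad|\xi_s|\le e^{CK(s-t)}|\xi| .
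\end{equation}

We use Bismut's integration by parts \cite{Bi} in the following form. Let $0<\tau\le T-t$ and $h_u=(\sigma\tau)^{-1}\xi_u1_{[t,t+\tau]}(u)$. Let $\nabla_h$ denote differentiation with respect to the path $B$ in the direction $\int_t^\cdot h_u\,du$, with $W$ fixed. By \eqref{tangent},
\begin{equation}\label{direction}
\nabla_hX_u=\min\big(1,(u-t)/\tau\big)\,\xi_u .
\end{equation}
Let $\Phi$ be a bounded functional of $(X,W)$ that is $C^1$ in $X$ with bounded derivative. Since $h$ is bounded and adapted, the duality formula \cite[Section 1.3]{Nu}, applied given $W$, reads
\begin{equation}\label{ibp}
\E[\nabla_h\Phi]=\E\Big[\Phi\int_t^{t+\tau}h_u\cdot dB_u\Big].
\end{equation}

Set $\gamma(t)=(T-t)^{-1/2}$.

\begin{lemma}\label{smooth}
Under \eqref{BK}, every smooth $\varphi$ with values in a Euclidean space, of any dimension, satisfies
\[
|D\varphi(t,x)|\le C_K\gamma(t)\sup|\varphi(T,\cdot)|+C_K\int_t^T(s-t)^{-1/2}\sup|\cL\varphi(s,\cdot)|\,ds .
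\]
\end{lemma}

\begin{proof}
For scalar $\psi$, apply \eqref{direction} and \eqref{ibp} with $\tau=s-t$ and $\Phi=\psi(X_s)$. By Cauchy--Schwarz and \eqref{tangent},
\[
|D_x\E\psi(X^{t,x}_s)|^2\le C_K(s-t)^{-1}\E|\psi(X^{t,x}_s)|^2 .
\]
Summing over components gives the same inequality for vector-valued $\psi$. Apply it to each term of \eqref{FK}.
\end{proof}

\begin{proposition}\label{apriori}
There are a constant $R_1$, depending only on the data, and numbers $\eps_1(K)\in(0,1]$ with the following property. If \eqref{BK} holds and $\eps\le\eps_1(K)$, then on $[t_0,T]$:
\begin{enumerate}[(i)]
\item $\|Z\|\le C_K$ and $\max_i|r^i|\le C_K\eps$;
\item $|\partial_\xi P|\le C_K|\xi|$ and $|\partial_\xi A|\le C_K\gamma|\xi|$;
\item $\|\theta O\|+\|O\theta\|\le C_K\langle\theta\rangle$ for all $\theta$, and $\|\cE\|\le C_K\eps\gamma$;
\item $\max_i|Y^i|\le R_0$, $\max_i|\cL Y^i|\le C$ and $\|A_\rd\|\le R_1$;
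\item $\|O(t,x)-O(t,x')\|\le C_K(\eps+n^{-1/2}|x-x'|)$;
\item $|Y(t,x)-Y(s,x)|\le C_K\sqrt{n|t-s|}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: first derivatives.} By \eqref{eqP} and Lemma \ref{data}(i), the matrix $Z$ and its rows $Z_i$ satisfy
\[
\|\cL Z\|\le C+CK\|Z\|,\qquad|\cL Z_i|\le C\eps+CK|Z_i| .
\]
Their terminal values are bounded by $C$ and $C\eps$. By \eqref{FK} and Gronwall's lemma, $\|Z\|\le C_K$ and $|Z_i|\le C_K\eps$. Since $|r^i|\le|Z_i|\|Q\|$, this proves (i).

\emph{Step 2: second and third derivatives.} Let $u_1(t)$ and $u_2(t)$ be the suprema of $|\partial_\xi P(t,x)|$ and $|D\partial_\xi P(t,x)|$ over $x$ and $|\xi|\le1$. Fix $|\xi|\le1$, and note that $|\partial_\xi A|\le u_2$.

The $i$th blocks of $\partial_\xi H_x$, $\partial_\xi H_{px}$ and $\partial_\xi H_{pp}$ are bounded by $C(|\xi_i|+|(A\xi)_i|)$. These arrays therefore have Euclidean norm at most $C_K$. From $Q=-H_{px}-H_{pp}A$ we get $|\partial_\xi Q|\le C_K(1+u_2)$. Next,
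\[
|\partial_\xi(ZQ)|\le|\partial_\xi Z|\,\|Q\|+\|Z\|\,|\partial_\xi Q|,\qquad|\partial_{Q\xi}P|\le CKu_1 .
\]
Hence \eqref{eqP}, \eqref{comm} and Lemma \ref{data}(iii) give
\begin{equation}\label{LdP}
|\cL\partial_\xi P|\le C_K(1+u_1+u_2),\qquad|\partial_\xi P(T)|\le C .
\end{equation}
By \eqref{FK} and Lemma \ref{smooth}, the sum $u=u_1+u_2$ satisfies
\[
u(t)\le C_K\gamma(t)+C_K\int_t^T(s-t)^{-1/2}u(s)\,ds .
\]
Substituting this inequality into itself gives $u(t)\le C_K\gamma(t)+C_K\int_t^Tu$. Thus $u\le C_K\gamma$. As $\gamma$ is integrable, \eqref{FK} and \eqref{LdP} now give $u_1\le C_K$. This proves (ii), and also $|\partial_\xi Q|\le C_K\gamma|\xi|$.

\emph{Step 3: rows and columns of $O$.} Let
\[
\omega(t)=\sup_{x}\sup_{\theta\ne0}\frac{\|\theta O(t,x)\|+\|O(t,x)\theta\|}{\langle\theta\rangle},
\]
which is at most $2K/\eps$. Every block row and block column of $O$ has operator norm at most $2\eps\omega$. In particular $\|[OQ]_\rd\|\le C_K\eps\omega$. Because $Z_{ii}=0$,
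\[
\partial_\xi r^i=-\sum_{j\ne i}\partial_\xi Z_{ij}\,(H_{pp}O)_{ji}+\sum_{j}Z_{ij}\,\partial_\xi Q_{ji}.
\]
Therefore
\[
|\partial_\xi r^i|\le C\eps\omega|\partial_\xi Z_i|+C_K\eps\Big(\sum_j|\partial_\xi Q_{ji}|^2\Big)^{1/2}.
\]
Square, sum over $i$, and use Step 2. We obtain
\begin{equation}\label{err}
\|Dr\|+\|[OQ]_\rd\|+\|\cE\|\le C_K\eps(\omega+\gamma).
\end{equation}
Since $\theta$ commutes with block diagonal matrices, \eqref{eqO} gives
\begin{align*}
\cL(\theta O)&=\Gamma(\theta O)-(\theta O)Q-\theta[S_f]_\ro+\theta\cE,\\
\cL(O\theta)&=(\Gamma+OH_{pp})(O\theta)-(O\theta)Q_\rd-[S_f]_\ro\theta+\cE\theta .
\end{align*}
By Lemma \ref{data}(ii), \eqref{err} and $\eps\max_i\theta_i\le\langle\theta\rangle$, both right-hand sides have operator norm at most $C_K\langle\theta\rangle(\omega+\gamma)$. So \eqref{FK} yields $\omega(t)\le C+C_K\int_t^T(\omega+\gamma)$, and $\omega\le C_K$. This proves (iii).

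\emph{Step 4: the diagonal.} Choose $\eps_1(K)$ so that $|r^i|\le1$. Then $|\cL Y^i|\le c_0|Y^i|+2c_0+1$ and $|Y^i(T)|\le c_0$. Hence $|Y^i|\le R_0$ and $|\cL Y^i|\le C$. Moreover,
\[
\cL|Y^i|^2\ge2Y^i\cdot\cL Y^i+\sigma^2|A_{ii}|^2,
\]
so $\E\int_t^T|A_{ii}(s,X_s)|^2ds\le C$ by \eqref{FK}. By \eqref{eqAd} and \eqref{err},
\[
|\cL A_{ii}|\le C(1+|A_{ii}|^2)+C_K\eps\gamma .
\]
Another use of \eqref{FK} gives $|A_{ii}|\le C+C_K\eps$. After decreasing $\eps_1(K)$, this proves (iv) with $R_1$ independent of $K$. Combining (ii) and (iv), we record that
\begin{equation}\label{Theta}
\|\Theta\|\le C,\qquad|\partial_\xi\Theta|\le C_K\gamma|\xi|\qquad\text{for }\Theta\in\{\Gamma,Q_\rd,H_{pp}\}.
\end{equation}

\emph{Step 5: slow variation of $O$.} Run $X=X^{t,x}$ and $X'=X^{t,x'}$ with the same noises, so that $|X_s-X'_s|\le C_K|x-x'|$. A prime marks evaluation at $(s,X'_s)$. Put $a=\eps+n^{-1/2}|x-x'|$.

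For $\Theta$ as in \eqref{Theta}, the weights $\theta_i=\|(\Theta-\Theta')_{ii}\|$ satisfy $\langle\theta\rangle\le C_K\gamma a$. By (iii),
\[
\|(\Theta-\Theta')O'\|+\|O'(\Theta-\Theta')\|\le C_K\gamma a .
\]
Write \eqref{eqO} as $\cL O=\Gamma O-OQ_\rd+OH_{pp}O-[S_f]_\ro+\cE$. With Lemma \ref{data}(iv) and the bound on $\cE$, we find
\[
\|\cL O-(\cL O)'\|\le C_K\|O-O'\|+C_K\gamma a .
\]
At time $T$ we have $\|O-O'\|\le C_Ka$. By It\^o's formula, $y(s)=\E\|O(s,X_s)-O(s,X'_s)\|$ therefore satisfies $y(s)\le C_Ka+C_K\int_s^Ty$. This proves (v).

\emph{Step 6: time regularity.} For $t<s$,
\begin{equation}\label{time}
Y(t,x)-Y(s,x)=\E\Big[Y(s,X_s)-Y(s,x)-\int_t^s\cL Y(u,X_u)\,du\Big].
\end{equation}
Since $\E|X_s-x|\le C\sqrt{n(s-t)}$ and $|\cL Y|\le C\sqrt n$, (vi) follows.
\end{proof}

By Lemma \ref{data}(i), we can fix $K_0\ge1$, depending only on the data, with $\|S_g\|\le K_0/2$.

\begin{lemma}\label{cont}
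Let $K\ge K_0$ and $\eps\le\eps_1(K)$. Suppose that, for every $t_0\in[0,T]$, hypothesis \eqref{BK} on $[t_0,T]$ implies $\|A\|\le K/2$ there. Then the network is solvable, and \eqref{BK} holds on $[0,T]$.
\end{lemma}

\begin{proof}
Consider the set of $t_0\in[0,T]$ such that the solution exists and satisfies \eqref{BK} on $[t_0,T]$. It contains $T$. It is closed, because Proposition \ref{apriori}(i) and (iv) bound $Dv$, so that the solution extends. It is open, by compactness of the torus and the improved bounds $|Y^i|\le R_0$ and $\|A\|\le K/2$.
\end{proof}

\section{Proofs of the concentration results}\label{s:conc}

\subsection{From the master equation to the Lipschitz bound}\label{s:ab}
We first compare the Nash system with the mean field Pontryagin system. The argument uses the regularity of $Y$ and none of $V$.

\begin{lemma}\label{compare}
Assume \eqref{BK}, $\eps\le\eps_1(K)$ and $t\ge t_0$. Let $\mu$ be a $W$-measurable flow. For each $i$, let $(\cX^i,\cY^i)$ solve \eqref{fb} on $[t,T]$ with $B^i$ in place of $B^1$ and with $\cY^i$ bounded. Suppose that the $\cX^i$ are independent given $W$, and that $\E[m^n_{\cX_s}|W]=\mu_s$. Then
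\[
\E|Y(s,\cX_s)-\cY_s|\le C_K\eps\sqrt n,\qquad s\in[t,T].
\]
\end{lemma}

\begin{proof}
Gronwall's lemma applied to \eqref{fb} gives $|\cY^i|\le R_0$. Take $q=d$. By conditional independence,
\begin{equation}\label{iid}
\E\|m^n_{\cX_s}-\mu_s\|_{-q}^2\le C/n\le C\eps^2 .
\end{equation}
Since $\|\cdot\|_{-q}$ is a Hilbert norm, for every $x$ we also have
\[
\sum_i\|m^{(i)}_x-m^n_x\|_{-q}^2=\sum_i\Big\|\sum_j(\Pi-J)_{ij}\delta_{x_j}\Big\|_{-q}^2\le C\eps^2n .
\]
Let $e^{F,i}_s=D_xF(\cX^i_s,m^{(i)}_{\cX_s})-D_xF(\cX^i_s,\mu_s)$, and define $e^{G,i}_T$ in the same way. By \eqref{weaklip}, $\E|e^F_s|+\E|e^G_T|\le C\eps\sqrt n$.

The drift of $Y(s,\cX_s)$ is $\cL Y+A(\beta-b)$, where $\beta^i=-H_p(\cX^i,\cY^i)$. Put $\zeta_s=Y(s,\cX_s)-\cY_s$, so that $|\beta-b|\le C|\zeta|$. By \eqref{eqP}, the drift of $\zeta$ is bounded by $C_K|\zeta|+|e^F|+|r|$. Also $\zeta_T=e^G_T$. Proposition \ref{apriori}(i) then gives
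\[
\E|\zeta_s|\le C_K\eps\sqrt n+C_K\int_s^T\E|\zeta_u|\,du,
\]
and Gronwall's lemma concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (a)$\Rightarrow$(b)]
Put $\overline Y^i(t,x)=V(t,x_i,m^n_x)$. By \eqref{LV}, the map $\overline Y(t,\cdot)$ is $2L_V$-Lipschitz. Set
\[
K=\max(K_0,\,4L_V+4R_1+2).
\]
Assume \eqref{BK} and $\eps\le\eps_1(K)$, and fix $(t,x)$ with $t\ge t_0$.

Let $\mu$ be the flow \eqref{mkv} issued from $(t,m^n_x)$. Let $\cX^i$ solve the equation in \eqref{mkv} from $x_i$, driven by $B^i$ and $W$, and let $\cY^i_s=V(s,\cX^i_s,\mu_s)$. Lemma \ref{compare} at $s=t$ gives
\begin{equation}\label{YV}
|Y(t,x)-\overline Y(t,x)|\le C_K\eps\sqrt n .
\end{equation}

Let $|\xi|=1$ and $x_u=x+u\sqrt n\,\xi$ for $0\le u\le\sqrt\eps$. Omitting $t$, the fundamental theorem of calculus gives
\[
O(x)\xi=\frac{Y(x_{\sqrt\eps})-Y(x)}{\sqrt{\eps n}}-\frac1{\sqrt\eps}\int_0^{\sqrt\eps}\big(A_\rd(x_u)+O(x_u)-O(x)\big)\xi\,du .
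\]
By \eqref{YV} at both endpoints, the first term has norm at most $2L_V+C_K\sqrt\eps$. By Proposition \ref{apriori}(iv) and (v), the second has norm at most $R_1+C_K\sqrt\eps$. Hence
\[
\|A\|\le2L_V+2R_1+C_K\sqrt\eps .
\]
Choose $\eps_0\le\eps_1(K)$ so that the last term is at most $1$ for $\eps\le\eps_0$. Then $\|A\|\le K/2$, and Lemma \ref{cont} applies. This proves (b), with constant $\max(K,R_0)$.
\end{proof}

Under (a), therefore, \eqref{BK}, Proposition \ref{apriori} and \eqref{YV} hold on $[0,T]$ for every network with $\eps\le\eps_0$.

\subsection{From the Lipschitz bound to concentration}
Assume (b). Then $b(t,\cdot)$ is Lipschitz, uniformly over the networks considered. Let $X=\cS(z)$, and let $X'$ solve $X'_s=z'_s+\int_t^s(b(u,X'_u)+e_u)\,du$. For each $i$,
\[
\sup_{u\le s}|X^i_u-X'^i_u|\le d_\infty(z^i,z'^i)+\int_t^s\big(|b^i(u,X_u)-b^i(u,X'_u)|+|e^i_u|\big)du .
\]
Minkowski's inequality and Gronwall's lemma give
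\begin{equation}\label{stab}
d_{n,2}(X,X')\le C_K\Big(d_{n,2}(z,z')+\int_t^T|e_u|\,du\Big).
\end{equation}

We use the following standard facts; see \cite{DGW,GL,BG}. Wiener measure satisfies $T_2(T)$ for the uniform distance. The inequality $T_2(\kappa)$ passes to products with the $\ell^2$ distance, with the same constant. It becomes $T_2(c^2\kappa)$ under a $c$-Lipschitz map. Finally, it implies that every $1$-Lipschitz $\Phi$ satisfies $\E e^{\lambda(\Phi-\E\Phi)}\le e^{\kappa\lambda^2/2}$ for all $\lambda\in\R$, and so has variance at most $\kappa$.

\begin{proof}[Proof of (b)$\Rightarrow$(c)$\Rightarrow$(d) and of Corollary \ref{conc}]
By \eqref{stab} with $e=0$, for fixed $w$ the equilibrium is a Lipschitz function of the initial states and of $(B^i)_i$. The Lipschitz constant does not depend on $w$ or on the network. This proves (c) and Corollary \ref{conc}.

Now assume (c). The complete graph has $\eps\le2n^{-1/2}$ for $n\ge3$. The real and imaginary parts of $\widehat{m^n_{X_s}}(k)$ are $2\pi|k|n^{-1/2}$-Lipschitz for $d_{n,2}$. So for large $n$,
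\[
\kappa_n(q)\le8\pi^2\kappa\sum_k|k|^2(1+|k|^2)^{-q},
\]
which is finite for $q>1+d/2$.
\end{proof}

\subsection{From fluctuations to the master equation}
In this subsection the network is the complete graph, and constants may also depend on $q$.

\begin{proposition}\label{response}
Suppose that $\kappa_n(q)\le\kappa$, that \eqref{BK} holds, and that $\eps\le\eps_1(K)$. Then, on $[t_0,T]$,
\[
\|O\|\le C\sqrt{(1+\kappa)K}+C_K\sqrt{(1+\kappa)/n}.
\]
\end{proposition}

\begin{proof}
Fix $(t,x)$ and unit vectors $\xi,\eta$. Let $X=X^{t,x}$, let $\xi_s$ solve \eqref{tangent}, and let
\[
\dot\eta_s=-\Gamma(s,X_s)^\top\eta_s,\qquad\eta_t=\eta .
\]
The matrix $\Gamma$ is block diagonal and bounded by $C$. Hence $|\eta^i_s|\le C|\eta^i|$ for each $i$, with a constant independent of $K$.

By \eqref{eqO}, the drift of $\eta_s\cdot O(s,X_s)\xi_s$ is $\eta_s\cdot(\cE-[S_f]_\ro)\xi_s$. With Proposition \ref{apriori}(iii), this gives
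\begin{equation}\label{dual}
|\eta\cdot O(t,x)\xi|\le\big|\E[\eta_T\cdot[S_g(X_T)]_\ro\xi_T]\big|+\int_t^T\big|\E[\eta_s\cdot[S_f(X_s)]_\ro\xi_s]\big|\,ds+C_Kn^{-1/2}.
\end{equation}
We bound the integrand at a fixed $s$. The terminal term is treated in the same way, with $G$ and $s=T$.

If $s\le t+1/K$, then $|\xi_s|\le C$ by \eqref{tangent}, and the integrand is at most $C$. Suppose now that $s>t+1/K$. Put
\[
\overline m=\E[m^n_{X_s}|W],\qquad\Lambda=\|m^n_{X_s}-\overline m\|_{-q}+1/n .
\]
Then $\E\Lambda^2\le2(1+\kappa)/n$. Define
\[
\Psi^i=D_xF(X^i_s,m^{(i)}_{X_s})-D_xF(X^i_s,\overline m),\qquad
\Upsilon^i=D^2_xF(X^i_s,m^{(i)}_{X_s})-D^2_xF(X^i_s,\overline m).
\]
On the complete graph $\|m^{(i)}_x-m^n_x\|_{-q}\le C/n$, so \eqref{weaklip} gives $|\Psi^i|+|\Upsilon^i|\le C\Lambda$.

We apply \eqref{ibp} with $\tau=1/K$ to
\[
\Phi=\sum_i\eta^i_s\cdot\Psi^i .
\]
We have $|\Phi|\le C\sqrt n\,\Lambda$. Also $\int|h_u|^2du\le CK$, because $|\xi_u|\le C$ on $[t,t+\tau]$. Therefore
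\begin{equation}\label{mainterm}
|\E[\nabla_h\Phi]|\le C\sqrt{(1+\kappa)K}.
\end{equation}

On the other hand, $\nabla_hX_s=\xi_s$ by \eqref{direction}, and $\nabla_h\overline m=0$ because $\overline m$ depends only on $W$. Thus
\begin{equation}\label{expand}
\nabla_h\Phi=\eta_s\cdot[S_f(X_s)]_\ro\xi_s+\sum_i\eta^i_s\cdot\Upsilon^i\xi^i_s+\sum_i\nabla_h\eta^i_s\cdot\Psi^i .
\end{equation}
The first sum is bounded by $C_K\Lambda$. For the second, differentiate the equation for $\eta^i$ to get
\[
|\nabla_h\eta^i_s|\le C|\eta^i|\int_t^s|\nabla_h\Gamma_{ii}(u,X_u)|\,du .
\]
By Cauchy--Schwarz in $i$, \eqref{Theta} and \eqref{direction},
\[
\sum_i|\nabla_h\eta^i_s|\le C\int_t^s|\nabla_h\Gamma(u,X_u)|\,du\le C_K\int_t^T\gamma(u)\,du\le C_K .
\]
So the second sum in \eqref{expand} is also bounded by $C_K\Lambda$. Taking expectations in \eqref{expand} and using \eqref{mainterm},
\[
\big|\E[\eta_s\cdot[S_f(X_s)]_\ro\xi_s]\big|\le C\sqrt{(1+\kappa)K}+C_K\sqrt{(1+\kappa)/n}.
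\]
Insert this in \eqref{dual}, and take the supremum over $\xi$ and $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (d)$\Rightarrow$(a)]
We work along a subsequence on which $\kappa_n(q)\le\kappa$. With $C$ as in Proposition \ref{response}, choose $K=C_*(1+\kappa)\ge K_0$, where $C_*$ is so large that
\[
R_1+C\sqrt{(1+\kappa)K}\le K/4 .
\]
For large $n$, that proposition shows that \eqref{BK} implies $\|A\|\le K/2$. By Lemma \ref{cont}, the conclusions of Proposition \ref{apriori} hold on $[0,T]$.

Uniqueness for \eqref{nash} implies that the solution is equivariant under permutations of the players. Hence $Y^i(t,x)=V^n(t,x_i,m^{(i)}_x)$, for a function $V^n$ defined on empirical measures of $n-1$ points. By Proposition \ref{apriori}(iii) with $\theta$ a coordinate vector, and by (iv),
\begin{equation}\label{rowlip}
|Y^i(t,x)-Y^i(t,x')|\le R_1|x_i-x'_i|+C_Kn^{-1/2}|x-x'| .
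\end{equation}
Optimizing over the labels of the other players shows that $V^n$ is Lipschitz in $(x,m)$ for $\cW_2$, uniformly in $n$. The $i$th component of \eqref{time}, with \eqref{rowlip}, shows that $V^n$ is uniformly $\frac12$-H\"older in time.

Extend each component of $V^n$ to the compact space $[0,T]\times\T^d\times\cP(\T^d)$, keeping its Lipschitz constant for the metric $|t-s|^{1/2}+|x-x'|+\cW_2$. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a continuous $V$ that satisfies \eqref{LV}. In particular,
\begin{equation}\label{driftconv}
\max_i\sup_{t,x}|b^i(t,x)-\widetilde b(t,x_i,m^n_x)|\to0 .
\end{equation}

It remains to check \eqref{mild}. Fix $(t,y,m)$, and choose $x=x(n)$ with $x_1=y$ and $m^n_x\to m$. Let $\mu^n$ and $\mu$ be the flows \eqref{mkv} issued from $m^n_x$ and $m$. Couple $X=X^{t,x}$ with the processes $\cX^i$ that start from $x_i$, use the same noises, and have drift $\widetilde b(s,\cdot,\mu^n_s)$.

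By \eqref{iid} and compactness of $\cP(\T^d)$, we have $\E\cW_2^2(m^n_{\cX_s},\mu^n_s)\to0$. Since $\widetilde b$ is Lipschitz, \eqref{driftconv} and Gronwall's lemma give $\max_i\E|X^i_s-\cX^i_s|^2\to0$. The Lipschitz property also gives $(\cX^1_s,\mu^n_s)\to(\cX^y_s,\mu_s)$. Hence $(X^1_s,m^{(1)}_{X_s})\to(\cX^y_s,\mu_s)$ in probability for each $s$. Finally, \eqref{eqP} and \eqref{FK} give
\[
Y^1(t,x)=\E\Big[D_xG(X^1_T,m^{(1)}_{X_T})+\int_t^T\big(D_xF(X^1_s,m^{(1)}_{X_s})-H_x(X^1_s,Y^1(s,X_s))+r^1(s,X_s)\big)ds\Big].
\]
Here $|r^1|\le C_K\eps\to0$, and bounded convergence yields \eqref{mild}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonunique}]
By Theorem \ref{main}, it suffices to show that (a) implies uniqueness. Take $n$ copies of a strong equilibrium, independent given $W$. On the complete graph, Lemma \ref{compare} and \eqref{YV} give $\E|\cY_s-\overline Y(s,\cX_s)|\le C_K\eps\sqrt n$. By exchangeability,
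\[
\E|\cY^1_s-V(s,\cX^1_s,m^n_{\cX_s})|\le C_K\eps .
\]
Letting $n\to\infty$, we get $\cY^1_s=V(s,\cX^1_s,\mu_s)$. So $\mu$ is the unique flow \eqref{mkv} issued from $(t,m)$.
\end{proof}

\section{Large deviations of the empirical measure}\label{s:ldp}

In this section and the next, (a) holds and $K$ is fixed as in Section \ref{s:ab}. Constants $C$ may now depend on $K$.

\begin{proof}[Proof of Theorem \ref{ldp}]
By \eqref{YV}, the drift of $\overline X$ differs from $b(t,\overline X_t)$ by at most $C\eps\sqrt n$. The two systems have the same inputs, so \eqref{stab} gives \eqref{sure}.

For $\overline X$ we use the pathwise contraction argument, which goes back to Tanaka \cite{Ta} and is also used in \cite{DLR2,CDFM}. Fix $w$. Let $\Omega_0=\T^d\times C_0([0,T];\R^d)$, with the bounded metric $|y-y'|+\min(1,\sup_t|\beta_t-\beta'_t|)$. For $M\in\cP(\cC)$ and $(y,\beta)\in\Omega_0$, let $\Xi_M(y,\beta)\in\cC$ solve
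\[
x_t=y+\int_0^t\widetilde b(s,x_s,M_s)\,ds+\sigma\beta_t+\sigma_0w_t .
\]
Since $\sigma>0$, and a path in the torus has a unique lift once its starting point is lifted, $\Xi_M$ is a Borel bijection from $\Omega_0$ onto $\cC$.

By Picard iteration, for each $\cQ\in\cP(\Omega_0)$ there is a unique $M=\Psi_w(\cQ)$ with $M=\cQ\circ\Xi_M^{-1}$. Solving two such equations on an optimal coupling and applying Gronwall's lemma shows that $\Psi_w$ is Lipschitz for $\cW_2$. Both underlying metrics are bounded, so $\Psi_w$ is weakly continuous. By uniqueness,
\begin{equation}\label{tanaka}
m^n_{\overline X}=\Psi_w\Big(\frac1n\sum_i\delta_{(X^i_0,B^i)}\Big)\qquad\text{when }W=w .
\end{equation}

Let $\mathbb W$ be Wiener measure. Sanov's theorem and the contraction principle give an LDP for \eqref{tanaka}, with good rate function
\[
M\mapsto\inf\{\cR(\cQ|\mu_0\otimes\mathbb W):\Psi_w(\cQ)=M\}.
\]
The only admissible $\cQ$ is the image of $M$ under $\Xi_M^{-1}$. Relative entropy is invariant under Borel bijections, so this rate equals $\cR(M|\PP^{M,w})$. When $\eps(\Pi_n)\to0$, the bound \eqref{sure} makes $m^n_X$ and $m^n_{\overline X}$ exponentially equivalent given $W=w$. The LDP transfers by \cite[Theorem 4.2.13]{DZ}.
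\end{proof}

\section{Local limits on graphs of bounded degree}\label{s:sparse}

Local limit theorems are usually derived from a bound on the total influence of distant vertices. Our estimates are in $\ell^2$ and give no such bound. For example, on the $\Delta$-regular tree with $c>1$ fixed and $\Delta$ large, the response matrix $(I+c\Pi)^{-1}$ is bounded on $\ell^2$, but its rows are not summable. We therefore estimate directly the distance from the equilibrium to the space of local rules.

\subsection{Local fields}
Fix $\Delta$ and a finite set $\mathsf E\subset C([0,T];\R^d)$. States are lifted to $\R^d$. An \emph{instance} is a graph in $\mathscr G_\Delta$, with $n$ vertices say, together with marks $z^i\in\mathsf E$. It carries Brownian motions $(B^i)_i$ and $W$, with natural filtration $(\cF_t)$.

A \emph{field} $U$ assigns to every instance a random vector $(U^i)$ or block matrix $(U^{ij})$, with blocks of a fixed size, such that
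\[
\|U\|_*^2=\sup_{\text{instances}}\frac1n\E|U|^2<\infty .
\]
A vector field is \emph{local} if, for some $R$, the entry $U^i$ is a fixed measurable function of $W$ and of the $R$-ball rooted at $i$ with marks $(z^j,B^j)$, invariant under rooted isomorphisms. For a matrix field, we require that $U^{ij}$ vanish when $j$ is outside this ball, and be such a function of the ball with second root $j$ otherwise.

Let $\rho(U)$ be the distance from $U$ to the local fields. This is a seminorm. For progressively measurable processes on an interval $I$, define $\rho_I$ in the same way, with $\E\int_I|U_s|^2ds$ in place of $\E|U|^2$.

There are finitely many $R$-balls with marks in $\mathsf E$. By truncation, every local field is therefore a limit of local fields with bounded entries.

If a map is $c$-Lipschitz for these norms and sends local fields to local fields, then it increases $\rho$ by a factor of at most $c$. This applies to the following maps:
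\begin{itemize}
\item $\dg$, $[\cdot]_\ro$, time integration, and conditional expectation given $\cF_s$;
\item $x\mapsto Df(x)$ and $x\mapsto Dg(x)$, by Lemma \ref{data}(iii);
\item $(x,Y)\mapsto H_x,H_p,H_{px},H_{pp}$, after a smooth cutoff of $H$ outside $\{|p|\le R_0+1\}$;
\item the map sending a vector field to its integrand against $B$ in the martingale representation theorem.
\end{itemize}
For the last map, the Lipschitz property is It\^o's isometry. Locality holds because a functional of the Brownian motions in a ball and of $W$ is represented using only these. The integrand is unique, so it can be chosen invariant under the automorphisms of the ball.

Products need a separate argument, since local approximations may have large operator norms.

\begin{lemma}\label{product}
If two matrix fields satisfy $\|U\|,\|U'\|\le c$ pointwise, then $\rho(UU')\le c(\rho(U)+\rho(U'))$. The same holds for $\rho_I$.
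\end{lemma}

\begin{proof}
Let $\chi(M)=M\psi(M^\top M)$, where $\psi(u)=\min(1,cu^{-1/2})$. This map truncates singular values at $c$. It is the Euclidean projection onto the convex set $\{\|M\|\le c\}$, so it is $1$-Lipschitz and fixes $U$ and $U'$. For local fields $\widehat U,\widehat U'$ with bounded entries, it follows that
\[
\|UU'-\chi(\widehat U)\chi(\widehat U')\|_*\le c\|U-\widehat U\|_*+c\|U'-\widehat U'\|_* .
\]
It remains to show that $\rho(\chi(\widehat U)\chi(\widehat U'))=0$.

The operator norms of $\widehat U$ and $\widehat U'$ are bounded uniformly over instances, since their entries, their ranges and the degrees are bounded. Approximate $\psi$ uniformly by polynomials on a large interval. Products and transposes of bounded local matrices are local. Hence $\chi(\widehat U)\chi(\widehat U')$ is a uniform limit of local fields in operator norm. Since $|M|\le\sqrt{nd}\,\|M\|$, it is also their limit in $\|\cdot\|_*$.
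\end{proof}

\subsection{Locality of the equilibrium}

\begin{proposition}\label{local}
For every $t\in[0,T]$ and every $\cF_t$-measurable vector field $\xi$, we have $\rho(P(t,\xi))\le C\rho(\xi)$.
\end{proposition}

\begin{proof}
Call $t$ \emph{good} if $\rho(P(t,\xi))=0$ for every local $\cF_t$-measurable $\xi$. At a good time the asserted inequality holds, with $C$ the constant in Proposition \ref{apriori}(ii). Indeed, a local approximation of $\xi$ can be replaced by its conditional expectation given $\cF_t$. The time $T$ is good, since $P(T)=Dg$.

Let $t_1$ be good, and let $I=[t,t_1]$ have length $\tau\le1$. Start the equilibrium $X$ at time $t$ from a local $\cF_t$-measurable field. Write $P_s,A_s,b_s,N_s$ for $P,A,b,\cL P$ evaluated at $(s,X_s)$, and put
\[
a=\rho_I(X)+\rho_I(P)+\rho_I(A)<\infty .
\]
By \eqref{eqP}, the process $N$ is built from $H_x$, $Df$ and $Z(H_{px}+H_{pp}A)$. The factors in this product are bounded in operator norm. So Lemma \ref{product} gives $\rho_I(N)\le Ca$. Also $\rho_I(b)\le Ca$. The initial state and the noises are local, and therefore
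\[
\rho(X_{t_1})+\rho_I(X)\le C\sqrt\tau\,a .
\]

Let $\Sigma=P_{t_1}-\int_IN_s\,ds$. As $t_1$ is good, $\rho(\Sigma)\le C\sqrt\tau\,a$. By It\^o's formula,
\[
P_s=\E[\Sigma|\cF_s]+\int_t^sN_u\,du,
\]
and $\sigma A_s$ is the integrand of $\dg\Sigma$ against $B$ on $I$. Hence $\rho_I(P)+\rho_I(A)\le C\sqrt\tau\,a$.

Altogether $a\le C\sqrt\tau\,a$. If $\tau$ is smaller than a constant that does not depend on $t_1$, then $a=0$, and so $\rho(P_t)\le\rho(\Sigma)=0$. Thus $t$ is good. Finitely many steps cover $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
First consider the deterministic field $x=\cS(z)$, whose inputs are the marks $z^i\in\mathsf E$. The map $s\mapsto b(s,x_s)$ is continuous for $\|\cdot\|_*$, by Proposition \ref{apriori}(vi) and the finiteness of $\mathsf E$. So Proposition \ref{local} gives
\[
\rho(x_t)\le\int_0^t\rho(b(s,x_s))\,ds\le C\int_0^t\rho(x_s)\,ds,
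\]
and $\rho(x_t)=0$ for all $t$. By taking expectations, we may choose the local approximations of $x_t$ to be deterministic.

The paths $x^i-z^i$ are uniformly Lipschitz in time. Interpolating their approximations on a fine time grid, we obtain the following statement. For every $\eta>0$ there are $R$ and a rule $\Xi$, assigning a path to each rooted $R$-ball with marks in $\mathsf E$, such that
\begin{equation}\label{rule}
\frac1n\sum_i d_\infty\big(\cS(z)^i,\Xi^i(z)\big)^2\le\eta^2\qquad\text{for every instance.}
\end{equation}
Here $\Xi^i(z)$ is the rule applied to the ball around $i$.

Now fix $w$ and $\eta>0$. Given $W=w$, the inputs $z^i=X^i_0+\sigma B^i+\sigma_0w$ are i.i.d. Choose a finite set $\mathsf E$ and a measurable rounding $z^i\mapsto\widehat z^i\in\mathsf E$ with $\E d_\infty(z^i,\widehat z^i)^2\le\eta^2$. By \eqref{stab} and \eqref{rule},
\begin{equation}\label{approx}
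\E\,\cW_2^2\big(m^n_X,m^n_{\Xi(\widehat z)}\big)\le C\eta^2\qquad\text{for every graph in }\mathscr G_\Delta .
\end{equation}

The measure $m^n_{\Xi(\widehat z)}$ is a fixed linear function of the frequencies of the finitely many marked $R$-balls. The means of these frequencies converge, to limits determined by the local limit of $\mathsf G_n$. Their variances tend to zero, because disjoint balls have independent marks and the degrees are bounded. Hence $m^n_{\Xi(\widehat z)}$ converges in probability to a deterministic measure $M_\eta$.

By \eqref{approx}, $\cW_2(M_\eta,M_{\eta'})\le C(\eta+\eta')$. So $M_\eta$ has a limit $M^w$ as $\eta\to0$, and $m^n_X\to M^w$ in probability. The roundings and rules do not depend on the sequence of graphs, so $M^w$ depends on it only through its local limit. Finally, \eqref{tanaka} and the law of large numbers give $m^n_{\overline X}\to\mu^w$. The last claim then follows from \eqref{sure}.
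\end{proof}

\section{An example}\label{s:example}

We consider a version of the Kuramoto game of \cite{CCS} with terminal coupling. Let $d=1$, $\sigma_0=0$, $H(x,p)=p^2/2$ and $F=0$. For $c\in\R$, let
\[
G(x,m)=-c\,e(x)\cdot\int e\,dm,\qquad e(x)=(\cos2\pi x,\sin2\pi x).
\]
The game is not monotone for $c>0$. Put $\Lambda(\tau,y,\vartheta)=\log\E\exp(\vartheta\cdot e(y+\sigma B^1_\tau))$.

Suppose a player expects $\int e\,d\mu_T=a$. By the Cole--Hopf transformation, her value function is $-\sigma^2\Lambda(T-t,x,ca/\sigma^2)$. Her optimal path has the Brownian law tilted by $\exp(ca\cdot e(\cX_T)/\sigma^2)$. Every solution $a\in\R^2$ of
\begin{equation}\label{fixed}
a-\int D_\vartheta\Lambda(T-t,y,ca/\sigma^2)\,m(dy)=0
\end{equation}
therefore gives a strong equilibrium from $(t,m)$. The matrix $D^2_\vartheta\Lambda$ is the covariance of a unit vector, so $0\le D^2_\vartheta\Lambda\le I$.

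Suppose first that $c<\sigma^2$. The Jacobian in $a$ of the left-hand side of \eqref{fixed} is then at least $(1-c^+/\sigma^2)I$. There is a unique solution $a(t,m)$. It satisfies $|a|\le1$, is continuous, and is Lipschitz in $m$. By uniqueness, $a(s,\mu_s)$ is constant along the equilibrium. It follows that
\[
V(t,x,m)=-\sigma^2\partial_x\Lambda\big(T-t,x,ca(t,m)/\sigma^2\big)
\]
is a Lipschitz solution. Conditions (a)--(d), and Theorems \ref{ldp} and \ref{sparse}, hold for every horizon $T$.

Suppose instead that $c(1-e^{-4\pi^2\sigma^2T})>2\sigma^2$. Take $t=0$ and let $m$ be uniform. Then \eqref{fixed} is the equation for critical points of the coercive function
\[
a\mapsto\tfrac12|a|^2-\frac{\sigma^2}c\int\Lambda(T,y,ca/\sigma^2)\,dy .
\]
The origin is a critical point. Since $\int D^2_\vartheta\Lambda(T,y,0)\,dy=\frac12(1-e^{-4\pi^2\sigma^2T})I$, it is not a minimum, so there is a second equilibrium. By Corollary \ref{nonunique}, $\kappa_n(q)\to\infty$ for every $q>1/2$.

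\section{Conclusions and open problems}

For the games considered here, a Lipschitz solution of the master equation is necessary and sufficient for uniform concentration at the scale $n^{-1/2}$. The same condition controls the Nash system on all good expanders. Several questions are not settled by our arguments.

Theorem \ref{main} is global in the starting point. When its conditions fail, it shows that some starting points have anomalous fluctuations. It does not locate these points or give the true size of the fluctuations, and we prove no LDP in that regime. We also do not claim that a Lipschitz solution is necessary for an LDP.

At fixed degree we obtain a law of large numbers, concentration, and the pathwise comparison \eqref{sure}, but no exact LDP. The annealed problem on random regular graphs involves graphs that are poor expanders, and there our estimates do not apply. Sparse Erd\H os--R\'enyi graphs raise a related difficulty through their vertices of atypical degree. Finally, we used boundedness of the first derivatives of the costs in an essential way, so the question in \cite{DLR2} about costs of quadratic growth is not addressed here.

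\end{document}
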